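\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\rk}{rk}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[The monodromy kernel for plane curves]{On the monodromy kernel of the family of smooth plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
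\begin{abstract}
The family of smooth plane curves of degree $d$ has a monodromy representation $\rho_d:\pi_1(\cP_d)\to\Mod(\Sigma_g)$, whose image is known to be a higher spin mapping class group. We describe its kernel for all $d\ge22$. Up to a central abelian group of rank one, it is the normal closure of a single explicit commutator in six of L\"onne's generators. We also present framed mapping class groups of large genus as Artin groups modulo two relations. The proof combines L\"onne's presentation, a complex of arcs, and an argument modelled on the centrality of $K_2$.
\end{abstract}
\maketitle

\section{Introduction}
Write $\cP_d$ for the space of smooth curves of degree $d$ in $\C P^2$, and put $g=\binom{d-1}{2}$. Transporting a curve around loops in $\cP_d$ defines a homomorphism
\[
\rho_d:\pi_1(\cP_d)\to\Mod(\Sigma_g)
\]
to the mapping class group. The subject of this paper is its kernel $K_d$.

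The image of $\rho_d$ is understood. Salter \cite{S1} observed that it preserves a $(d-3)$-spin structure $\phi_d$, and showed that for $d=5$ it is the whole stabilizer $\Mod(\Sigma_g)[\phi_d]$. Following work of Cr\'etois--Lang \cite{CL}, this was proved in all higher degrees by Salter \cite{S2} and Calderon--Salter \cite{CS1}. Banerjee--Salter \cite{BS} have extended it to sufficiently ample linear systems on simply connected surfaces.

Much less is known about the kernel. Dolgachev--Libgober \cite{DL} found that $K_3$ has order $27$, and R.~Harris \cite{Ha} found that $K_4$ is the product of $\Z/3\Z$ with a free group of infinite rank. In higher degree the results in the literature are lower bounds: $K_d$ is infinite by work of Kuno \cite{Ku}, and Salter \cite{S3}, building on Carlson--Toledo \cite{CT}, showed that it contains a nonabelian free group. Our main theorem shows that essentially all of $K_d$ comes from one relation.

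L\"onne \cite{L2} gave a presentation of $\pi_1(\cP_d)$ with one generator $\sigma_u$ for each vertex $u$ of a triangular grid $\Gamma_d$. The grid contains copies of the affine Dynkin diagram $\widetilde D_5$, consisting of an edge $vw$ with leaves $p,q$ attached to $v$ and leaves $a,a'$ attached to $w$. For the copy specified in Section \ref{sec:lonne}, set
\begin{equation}\label{eq:lambda}
\sigma_y=\sigma_v\sigma_w\sigma_v^{-1},\qquad
\lambda=\big[(\sigma_a\sigma_q)\sigma_y(\sigma_a\sigma_q)^{-1},\ (\sigma_{a'}\sigma_p)\sigma_y(\sigma_{a'}\sigma_p)^{-1}\big].
\end{equation}

\begin{maintheorem}\label{thm:A}
For $d\ge22$, the element $\lambda$ lies in $K_d$, and $\rho_d$ induces a central extension
\[
1\to Z_d\to\pi_1(\cP_d)/\ncl{\lambda}\to\Mod(\Sigma_g)[\phi_d]\to1
\]
in which $Z_d$ is a finitely generated abelian group of rank one. Moreover $\ncl\lambda=[\pi_1(\cP_d),K_d]$.
\end{maintheorem}

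We do not compute the torsion subgroup of $Z_d$, and we do not expect the bound $22$ to be optimal.

Theorem \ref{thm:A} is deduced from a statement about affine curves, where the kernel can be identified exactly. Let $S$ be the Milnor fiber of $x^d+y^d$ with its natural framing $\phi$. Let $B(\Gamma_d)$ be the fundamental group of the discriminant complement in a versal deformation of this singularity. It is again generated by the $\sigma_u$. Its image in $\Mod(S)$ is the framed mapping class group $\Mod(S)[\phi]$ by Portilla Cuadrado--Salter \cite{PS}, who also deduced from a theorem of Wajnryb \cite{W2} that the kernel is nontrivial.

\begin{maintheorem}\label{thm:B}
For $d\ge22$, the group $B(\Gamma_d)/\ncl\lambda$ is a central extension of $\Mod(S)[\phi]$ by $\Z$. There are words of exponent sum $24$ in the $\sigma_u$ that are trivial in $\Mod(S)$, and for any such word $\zeta$,
\[
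\Mod(S)[\phi]\cong B(\Gamma_d)/\ncl{\lambda,\zeta}.
\]
\end{maintheorem}

The same argument gives a framed counterpart of the presentations of the mapping class group due to Wajnryb \cite{W1} and Matsumoto \cite{Ma}. Let $\mathcal T_{m,n}$ be the tree obtained from $\widetilde D_5$ by prolonging $p$ and $q$ to arms with $m$ and $n$ vertices, and attaching a new leaf $f$ to $a'$. Let $A(\mathcal T_{m,n})$ be its Artin group.

\begin{maintheorem}\label{thm:C}
Let $\phi$ be any framing of a surface $F$ of genus $h\ge15$ with one boundary component. Then
\[
\Mod(F)[\phi]\cong A(\mathcal T_{m,n})/\ncl{\lambda,\zeta},
\]
where $(m,n)$ is $(12,2h-17)$ or $(14,2h-19)$ according to the Arf invariant of $\phi$. The generators are Dehn twists, and $\zeta$ is any relation of exponent sum $24$ among them.
\end{maintheorem}

The proofs add vanishing cycles one at a time. For the inductive step, we show that attaching a handle to a framed surface of large genus introduces only commutation relations and one braid relation. This rests on the disordered arc complex of Harr--Vistrup--Wahl \cite{HVW}. The induction must therefore begin in large genus, where no presentation is at hand. To begin it we borrow the idea behind Steinberg's theorem that $K_2$ is central \cite[\S5]{Mi}: the kernel of a homomorphism centralizes any subgroup that it normalizes and on which the homomorphism is injective. Imposing $\lambda=1$ creates such a subgroup, which maps to a group of point-pushing maps. We also rely on the generation theorem of Calderon--Salter \cite{CS2} and the homology computations of Randal-Williams \cite{RW1}.

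\para{Outline} Section \ref{sec:framed} gathers known facts about framed mapping class groups, and Section \ref{sec:handle} determines the effect of attaching a handle. Section \ref{sec:lonne} introduces L\"onne's vanishing cycles and shows that $\lambda$ acts trivially. The induction begins in Section \ref{sec:tree} and is completed in Section \ref{sec:BC}, which proves Theorems \ref{thm:B} and \ref{thm:C}. Section \ref{sec:A} passes to projective curves and proves Theorem \ref{thm:A}.

\section{Results on framed mapping class groups}\label{sec:framed}
Until Section \ref{sec:A}, all surfaces are compact, connected and oriented, with nonempty boundary. Mapping classes fix the boundary pointwise. A \emph{curve} is a simple closed curve, and $T_c$ is the right-handed Dehn twist about $c$. We write $\rk F$ for the rank of $H_1(F;\Z)$, and $F\setminus\alpha$ for $F$ cut along $\alpha$.

\subsection{Framings}
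A \emph{framing} $\phi$ of $F$ is a nowhere-vanishing vector field, up to homotopy relative to $\partial F$. Its stabilizer in $\Mod(F)$ is written $\Mod(F)[\phi]$. A framing assigns a winding number $\phi(\beta)$ to each oriented curve $\beta$, and to each oriented arc with fixed endpoints and end directions. These satisfy
\begin{equation}\label{eq:TL}
\phi(T_c(\beta))=\phi(\beta)+\langle\beta,c\rangle\,\phi(c).
\end{equation}
A curve is \emph{admissible} if it is nonseparating and has winding number zero. Twists about admissible curves preserve $\phi$.

Call a subsurface $F'\subset F$ \emph{injective} if $H_1(F')\to H_1(F)$ is injective. No complementary component is then a disk, or an annulus with both ends on $F'$, so $\Mod(F')$ embeds in $\Mod(F)$ \cite[Theorem 3.18]{FM}. Two framings of $F'$ with the same boundary values differ by a class in $H^1(F',\partial F')\cong H_1(F')$. Hence $\Mod(F')\cap\Mod(F)[\phi]=\Mod(F')[\phi]$.

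In genus at least two, framings with given boundary values are classified up to mapping classes by an Arf invariant \cite[\S2]{RW1}. This has the following standard consequences; see also \cite[\S2]{CS2}.

\begin{proposition}[Framed change of coordinates]\label{prop:coc}
Let $(F,\phi)$ have genus at least two.
\begin{enumerate}
\item Let $(\beta_i)$ be a system of oriented curves and arcs, disjoint except at endpoints, whose complement is connected of genus at least two. Let $(\beta_i')$ be its image under a mapping class. If $\phi(\beta_i)=\phi(\beta_i')$ for all $i$, then some element of $\Mod(F)[\phi]$ takes $(\beta_i)$ to $(\beta_i')$.
\item There is a nonseparating curve on $F$ of winding number $1$.
\end{enumerate}
\end{proposition}

\subsection{Generators and homology}
Suppose a set of curves meet pairwise at most once and their intersection graph is a tree. The genus of their regular neighborhood is half the rank of the intersection form, which is the largest size of a matching in the tree. We call the set an \emph{E-tree} if the tree contains the diagram $E_6$ and this genus is at least $5$.

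\begin{definition}
A sequence of curves $z_1,\dots,z_n$ is an \emph{assemblage} of $F$ if there are subsurfaces $F_1\subset\dots\subset F_n=F$ such that $F_1$ is a neighborhood of $z_1$, and for $m\ge2$ the curve $z_m$ meets $F_{m-1}$ in a single nonseparating arc and $F_m$ is a neighborhood of $F_{m-1}\cup z_m$. It has \emph{type E} if some initial segment is an E-tree.
\end{definition}

Thus $F_m$ is obtained from $F_{m-1}$ by attaching a handle, whose cocore meets $z_m$ once and misses the earlier curves.

\begin{theorem}[{Calderon--Salter \cite[Theorem B]{CS2}}]\label{thm:CS}
If $z_1,\dots,z_n$ is an assemblage of $F$ of type E and every $z_m$ is admissible, then the twists $T_{z_m}$ generate $\Mod(F)[\phi]$.
\end{theorem}

\begin{theorem}[Randal-Williams \cite{RW1}]\label{thm:RW}
If $F$ has genus $h$ and $6k\le 2h-8$, then $H_k(\Mod(F)[\phi];\Z)$ is isomorphic to the $k$th homology group of a component of $\Omega^2QS^0$. In particular, for $h\ge10$,
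\[
H_1(\Mod(F)[\phi];\Z)=\Z/24\Z,\qquad H_2(\Mod(F)[\phi];\Z)=0.
\]
\end{theorem}
The second assertion follows from the first by Hopf's exact sequence, since the component has $\pi_1=\pi_3^s=\Z/24\Z$ and $\pi_2=\pi_4^s=0$.

\section{Attaching a handle}\label{sec:handle}
This section proves the following relative presentation.

\begin{proposition}\label{prop:handle}
Let $(F,\phi)$ have genus at least $12$, and suppose $F$ is obtained from $F'$ by attaching a handle with cocore $e$. Let $c$ be an admissible curve meeting $e$ once, and put $\alpha=c\cap F'$. Let $b\subset F'$ be an admissible curve meeting $\alpha$ once, with $F'\setminus(\alpha\cup b)$ connected. Then $t\mapsto T_c$ identifies $\Mod(F)[\phi]$ with the quotient of $\Mod(F')[\phi]*\langle t\rangle$ by the relations
\[
tT_bt=T_btT_b,\qquad th=ht\quad\text{for all }h\in\Mod(F'\setminus\alpha)[\phi].
\]
\end{proposition}

\subsection{Disordered arcs}
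Let $o_0,o_1\in\partial F$ be the endpoints of $e$. The \emph{disordered arc complex} $D$ has as vertices the isotopy classes of nonseparating arcs from $o_0$ to $o_1$. Several arcs span a simplex if they are disjoint except at their endpoints, have connected complement, and occur in the same counterclockwise order at $o_0$ as at $o_1$. The vertices of each simplex are thereby ordered. We write $\sigma<\tau$ when $\sigma\cup\tau$ is a simplex in which the arcs of $\sigma$ precede those of $\tau$. We choose between the order and its reverse so that an arc precedes its image under the twist about a curve crossing it once.

Put $\kappa=2h+\nu$, where $h$ is the genus of $F$ and $\nu\in\{1,2\}$ is the number of boundary components meeting $\{o_0,o_1\}$.

\begin{theorem}[Harr--Vistrup--Wahl \cite{HVW}]\label{thm:HVW}
The complex $D$ is $\frac{\kappa-5}{3}$-connected.
\end{theorem}

The simplices $\tau>\sigma$ form the disordered arc complex of $F\setminus\sigma$, based at the last corners at $o_0$ and $o_1$. Cutting along one arc in this way replaces $(h,\nu)=(h,2)$ by $(h,1)$, and $(h,1)$ by $(h-1,2)$. So it lowers $\kappa$ by one.

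Let $W\subset D$ be the full subcomplex on the arcs with the same winding number as $e$.

\begin{lemma}\label{lem:W}
If $h\ge12$, then $W$ is connected and simply connected.
\end{lemma}
\begin{proof}
\para{Step 1: An auxiliary complex} Let $\sigma$ be empty, a vertex or an edge of $D$. Let $X_k(\sigma)\subset D^k$ be the union of the cells $\tau_1\times\dots\times\tau_k$ with $\sigma<\tau_1<\dots<\tau_k$. We claim that $X_k(\sigma)$ is connected and simply connected for $k\le15$.

The complex $X_0(\sigma)$ is a point. Over an open $j$-cell, the projection $X_k(\sigma)\to X_{k-1}(\sigma)$ is a product. Its fiber is the disordered arc complex of $F$ cut along at most $16+j$ arcs. Since $\kappa\ge25$, this fiber is $\frac{4-j}{3}$-connected. The fibers over vertices are thus simply connected and those over edges are connected, so the preimage of the $1$-skeleton has the same fundamental group as the $1$-skeleton. This preimage contains the $1$-skeleton of $X_k(\sigma)$. The fibers over $2$-cells are nonempty, so every $2$-cell lifts. The claim follows by induction.

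Write $X(\sigma)$ for the $2$-skeleton of $X_{15}(\sigma)$, and $X=X(\emptyset)$.

\para{Step 2: A map $X\to W$} Let $A$ be a simplex of $D$ with five arcs. Thickening these arcs and the sectors they span at $o_0$ and $o_1$ gives a subsurface $N(A)$ of genus two. By Proposition \ref{prop:coc}(2), it contains a nonseparating curve of winding number $1$. Take an arc in $N(A)$ from $o_0$ to $o_1$ crossing this curve once. By \eqref{eq:TL}, twisting it about the curve produces an arc $z(A)\subset N(A)$ with the same winding number as $e$. Fix one such arc for each $A$.

Suppose $A$ occurs as five consecutive arcs of a simplex. Replacing them by $z(A)$ gives another simplex. Indeed, disjointness and the orders are clearly preserved. A system of arcs has connected complement exactly when it is linearly independent in $H_1(F,\partial F;\Z/2\Z)$, and $z(A)$ is a nonzero combination of the arcs of $A$.

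Divide the fifteen factors of a cell of $X$ into three consecutive blocks of five. As the cell has dimension at most two, at least one block consists entirely of vertices. Assign to the cell the simplex of $W$ spanned by the arcs $z(A)$, for $A$ running over all such blocks. This is an order-reversing map of face posets, so it defines a continuous map $\Phi:X\to W$. For each vertex or edge $\sigma$ of $W$, it carries $X(\sigma)$ into the closed star of $\sigma$.

\para{Step 3: Conclusion} The connected set $\Phi(X)$ meets the star of every vertex, so $W$ is connected. Let $\beta_0,\beta_1,\dots,\beta_m=\beta_0$ be an edge loop in $W$. Choose $\xi_i\in X(\{\beta_i,\beta_{i+1}\})$, and join $\xi_{i-1}$ to $\xi_i$ inside $X(\beta_i)$. This gives a loop $\xi$ in $X$. Stars are contractible, so $\Phi(\xi)$ is homotopic to the given loop. It is null-homotopic by Step 1.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:handle}]
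By the classification of surfaces, $\Mod(F)$ is transitive on the simplices of $D$ of each dimension. By Proposition \ref{prop:coc}(1), $\Mod(F)[\phi]$ is therefore transitive on the vertices, edges and triangles of $W$. It preserves the order on each simplex.

The pair $(e,T_ce)$ is an edge of $W$. Its images under $T_b$ and $T_cT_b$ are $(e,T_bT_ce)$ and $(T_ce,T_bT_ce)$. The complement of these three arcs is $F'\setminus(\alpha\cup b)$, so they span a triangle.

The stabilizer of $e$ is $\Mod(F')[\phi]$. The stabilizer of the edge is $\Mod(F'\setminus\alpha)[\phi]$, and $T_c$ commutes with it. Since $W$ is simply connected, Brown's theorem \cite{Br} presents $\Mod(F)[\phi]$ by the vertex stabilizer, one generator $t$ for the edge, the conjugation relations for the edge stabilizer, and one relation for the triangle. By the previous paragraph, the last relation is $tT_bt=T_btT_b$.
\end{proof}

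\section{L\"onne's vanishing cycles}\label{sec:lonne}
\subsection{The presentation}
The graph $\Gamma_d$ has vertices $(i,j)$ with $1\le i,j\le d-1$. There is an arrow from $u$ to each of $u+(1,1)$, $u-(1,0)$ and $u-(0,1)$ that is a vertex. Every triangle is then a directed cycle. This is the graph of \cite[\S5]{S1} with one coordinate reversed. Rotating the grid by a half-turn reverses all arrows, so their overall direction is a matter of labeling.

\begin{theorem}[L\"onne \cite{L1,L2}]\label{thm:lonne}
The group $B(\Gamma_d)$ has a generator $\sigma_u$ for each vertex $u$, subject to the following relations:
\begin{enumerate}
\item $\sigma_s\sigma_t=\sigma_t\sigma_s$ if $s$ and $t$ are not adjacent;
\item $\sigma_s\sigma_t\sigma_s=\sigma_t\sigma_s\sigma_t$ if $s$ and $t$ are adjacent;
\item $\sigma_s\sigma_t\sigma_u\sigma_s=\sigma_t\sigma_u\sigma_s\sigma_t$ for each triangle $s\to t\to u\to s$.
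\end{enumerate}
The group $\pi_1(\cP_d)$ is a quotient of $B(\Gamma_d)$. In both groups the $\sigma_u$ come from a geometric basis of loops around the $(d-1)^2$ distinct critical values of a polynomial $P_0=x^d+y^d+\nu_xx+\nu_yy$.
\end{theorem}

In the presence of (2), relation (3) says that
\begin{equation}\label{eq:tri}
\sigma_s\text{ commutes with }\sigma_t\sigma_u\sigma_t^{-1}=\sigma_u^{-1}\sigma_t\sigma_u.
\end{equation}

Identify the interior of $S$ with a smooth level set of $P_0$, framed by the Hamiltonian vector field of $P_0$. The monodromy $\mu:B(\Gamma_d)\to\Mod(S)$ sends $\sigma_u$ to the twist about a vanishing cycle, which we also call $u$. These curves form a basis of $H_1(S;\Z)$, and they are admissible \cite{PS}. By relations (1) and (2) and \cite[\S3.5]{FM}, adjacent vertices give curves meeting once, and nonadjacent vertices give disjoint curves. By \eqref{eq:tri}, if $s,t,u$ form a triangle then $s$ is disjoint from one of the two curves $T_t^{\pm1}(u)$.

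\subsection{Subsurfaces filled by vanishing cycles}
Give $S$ a hyperbolic metric with geodesic boundary. We represent curves, arcs and boundaries of injective subsurfaces by geodesics. For a set $Z$ of curves with connected union, let $S(Z)$ be the subsurface they fill. It is obtained from a neighborhood of their union by adding the complementary disks. Every essential arc in $S(Z)$ meets a curve of $Z$.

\begin{lemma}\label{lem:fill}
Let $F\subset S$ be injective, and let $Z$ be a set of $\rk F$ homologically independent curves in $F$ with connected union. Then $S(Z)=F$ up to isotopy.
\end{lemma}
\begin{proof}
We have $S(Z)\subset F$ and $\rk S(Z)\ge\rk F$. Comparing Euler characteristics shows that the complement consists of annuli. If one of these had both ends on $S(Z)$, the image of $H_1(S(Z))$ would have rank less than $\rk F$. So all of them are collars of $\partial F$.
\end{proof}

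\begin{definition}
A \emph{shelling} of a set $V$ of vertices is an ordering of $V$ in which, for each vertex after the first, the earlier neighbors span a nonempty connected subgraph. It has \emph{type E} if it begins with an E-tree.
\end{definition}

\begin{lemma}\label{lem:shell}
A shelling of $V$ is an assemblage of $S(V)$, and $S(V)$ is injective with $\rk S(V)=|V|$.
\end{lemma}
\begin{proof}
This is clear for $|V|\le2$. Assume it for $V$, and let $c$ be the next vertex. By homological independence, $c$ does not lie in $S(V)$. So $c\cap S(V)$ is a union of essential arcs, each containing a crossing of $c$ with a neighbor.

Let $t,u\in V$ be adjacent neighbors of $c$. They fill a one-holed torus $R\subset S(V)$. The arcs of $c\cap R$ avoid one of the curves $T_t^{\pm1}(u)$. There is only one isotopy class of such arcs, and it crosses both $t$ and $u$. As $c$ meets $t$ only once, $c\cap R$ is a single arc. Thus the crossings of $c$ with $t$ and with $u$ lie on the same component of $c\cap S(V)$.

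The neighbors of $c$ span a connected graph, so $c\cap S(V)$ is a single arc. It is nonseparating because it crosses a neighbor once. The homology of a neighborhood of $S(V)\cup c$ has basis $V\cup\{c\}$, and this neighborhood is $S(V\cup\{c\})$ by Lemma \ref{lem:fill}.
\end{proof}

\subsection{The element $\lambda$}
Assume from now on that $d\ge22$. Set
\begin{gather*}
v=(12,12),\quad w=(13,13),\quad a=(14,13),\quad a'=(13,14),\quad f=(13,15),\\
p_k=(12,12-k),\qquad q_k=(12-k,12)\qquad(1\le k\le11).
\end{gather*}
These vertices span a copy of $\mathcal T_{11,11}$. Put $p=p_1$ and $q=q_1$, and define $\lambda$ by \eqref{eq:lambda}. Everything said below about this configuration applies equally to its translates. Relations of the following kind were first found by Labru\`ere \cite{La}.

\begin{lemma}\label{lem:lambda}
We have $\mu(\lambda)=1$.
\end{lemma}
\begin{proof}
Let $y=T_v(w)$. The curves $p,q,a,a'$ are pairwise disjoint and each meets $y$ once, so the five curves fill a four-holed torus $R$. We claim that the four curves cross $y$ in the cyclic order $p,a,a',q$, up to reversal. Since $y$ runs once along $w$ and then once along $v$, the curves $a$ and $a'$ are consecutive. It remains to show that $p$ and $a$ are consecutive.

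Let $n=(13,12)$. Apply \eqref{eq:tri} to the triangles $n\to v\to w$, $n\to v\to p$ and $n\to a\to w$. We find that $\sigma_n$ commutes with
\[
\sigma_y,\qquad \sigma_p^{-1}\sigma_v\sigma_p,\qquad\sigma_a\sigma_w\sigma_a^{-1}.
\]
It therefore commutes with the conjugate of the third element by the second, which is $\sigma_p^{-1}\sigma_a\sigma_y\sigma_a^{-1}\sigma_p$. So $n$ is disjoint from $y$ and from $y'=T_p^{-1}T_a(y)$. It is also disjoint from $q$ and $a'$, and it meets $p$ once. If $p$ and $a$ were not consecutive, the arc of $n\cap R$ that crosses $p$ would be confined between $q$ and $a'$, and so would miss $a$. Its algebraic intersection number with $[y']=[y]\pm[p]\pm[a]$ would then be $\pm1$. This contradiction proves the claim.

Model $R$ as the torus $(\R/4\Z)\times(\R/\Z)$, with coordinates $(s,t)$ and small holes at the points $(k+\frac12,\frac12)$. Take $y=\{t=0\}$, and take $p,a,a',q$ to be the circles $s=1,2,3,4$. Up to the sign of $t$, the curves $T_pT_{a'}(y)$ and $T_aT_q(y)$ are the parallel lines $t=s/2$ and $t=(s-1)/2$. They are disjoint, so their twists commute.
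\end{proof}

\section{A tree of vanishing cycles}\label{sec:tree}
Fix a set $I$ of vertices containing our copy of $\mathcal T_{11,11}$. Let $G$ be the group with generators $\sigma_u$ for $u\in I$, subject to those relations of Theorem \ref{thm:lonne} that involve only vertices of $I$, and to $\lambda=1$. It carries the monodromy $\mu:G\to\Mod(S)$ and the exponent sum $\varepsilon:G\to\Z$.

\begin{definition}
For $V\subset I$, let $G(V)\le G$ be generated by the $\sigma_u$ with $u\in V$, and let $K(V)=G(V)\cap\ker\mu$. We call $V$ \emph{faithful} if $\varepsilon$ is injective on $K(V)$, that is, if $(\mu,\varepsilon)$ embeds $G(V)$ in $\Mod(S)\times\Z$.
\end{definition}

Subsets of faithful sets are faithful. If $V$ is faithful, then $K(V)$ is central in $G(V)$.

Let $Y$ be the path $p_{11},\dots,p_1,v,q_1,\dots,q_{11}$, and put
\[
V_0=Y\cup\{w,a\},\qquad V_1=V_0\cup\{a'\}.
\]
The sets $Y\cup\{w\}$, $V_0$ and $V_1$ are E-trees, and $S(V_0)$ has genus $12$.

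\begin{proposition}\label{prop:base}
The set $V_1$ is faithful.
\end{proposition}
\begin{proof}
Root the tree $V_0$ at $a$. Put $x_a=\sigma_{a'}\sigma_a^{-1}$. For a vertex $u$ with parent $t$, put
\[
x_u=(\sigma_t\sigma_u)\,x_t\,(\sigma_t\sigma_u)^{-1}.
\]
Let $\Pi\le G$ be generated by the $x_u$ for $u\in V_0$.

\para{Step 1: Relations along a path} Consider either of the two maximal paths starting at $a$. Write $s_1,s_2,\dots$ for the generators along it, and $x_1,x_2,\dots$ for the corresponding elements of $\Pi$. We claim that $x_k$ commutes with $s_l$ for $l\ne k\pm1$, and that
\begin{equation}\label{eq:D}
s_{k+1}x_ks_{k+1}^{-1}=x_kx_{k+1},\qquad s_kx_{k+1}s_k^{-1}=x_k^{-1}x_{k+1}.
\end{equation}
This is the familiar structure of Artin groups of type $D$ \cite{PV}, and we include the short verification.

Assume inductively that $x_k$ commutes with $s_l$ for $l\neq k\pm1$, and that $x_ks_k$ satisfies the braid relation with $s_{k+1}$. Both hold for $k=1$, since $x_1s_1=\sigma_{a'}$. Expanding the braid relation gives the first formula of \eqref{eq:D}, and conjugating that formula by $s_k$ gives the second. The first formula also reads
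\begin{equation}\label{eq:twin}
x_{k+1}s_{k+1}=x_k^{-1}s_{k+1}x_k.
\end{equation}
Hence $x_{k+1}s_{k+1}$ satisfies the braid relation with $s_{k+2}$, and $x_{k+1}$ commutes with $s_l$ for $l>k+2$ and for $l<k-1$. Conjugation by $s_ks_{k+1}$ takes the commuting pair $(x_k,s_k)$ to $(x_{k+1},s_{k+1})$. Conjugation by $s_ks_{k+1}s_{k-1}s_k$ takes the commuting pair $(x_{k-1},s_{k+1})$ to $(x_{k+1},s_{k-1})$. This completes the induction.

\para{Step 2: $G(V_0)$ normalizes $\Pi$} We first show that $\sigma_p$ commutes with $x_q$. By \eqref{eq:twin}, this means that $\sigma_p$ commutes with $x_v^{-1}\sigma_qx_v$. Put $\gamma=\sigma_w\sigma_v\sigma_a\sigma_w$. Then
\[
\gamma^{-1}x_v\gamma=x_a,\qquad \gamma^{-1}\sigma_p\gamma=\sigma_p\sigma_y\sigma_p^{-1},\qquad\gamma^{-1}\sigma_q\gamma=\sigma_q\sigma_y\sigma_q^{-1}.
\]
So conjugation by $\sigma_{a'}\gamma^{-1}$ takes $x_v^{-1}\sigma_qx_v$ and $\sigma_p$ to the two entries of the commutator $\lambda$, and these commute in $G$.

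It remains to see how the generators of one arm act on the elements $x_u$ of the other. Note that $x_{q_k}$ is a conjugate of $x_q$ by generators from the $q$-arm, and likewise for the $p$-arm. For $l\ge2$, the element $\sigma_{p_l}$ commutes with $x_v$ and $\sigma_q$, and hence with $x_q$ by \eqref{eq:twin}. Thus every $\sigma_{p_l}$ commutes with every $x_{q_k}$. In the same way, $\sigma_{q_l}$ commutes with every $x_{p_k}$ when $l\ge2$.

Finally, conjugate $x_v$ by $\sigma_q\sigma_p=\sigma_p\sigma_q$. Using \eqref{eq:D} we obtain
\[
x_vx_q\cdot\sigma_qx_p\sigma_q^{-1}=x_vx_px_q.
\]
So $x_q\sigma_q$ commutes with $x_p$. It also commutes with every $\sigma_{p_l}$, and hence with every $x_{p_k}$. Therefore $\sigma_q^{\pm1}$ acts on $x_{p_k}$ as conjugation by $x_q^{\mp1}$. Together with Step 1, this shows that each $\sigma_u^{\pm1}$ with $u\in V_0$ conjugates $\Pi$ into itself.

\para{Step 3: $\mu$ is injective on $\Pi$} The curve $w$ is crossed only by $v$, $a$ and $a'$, so one of its arcs from $a$ to $a'$ meets no other curve of $V_1$. A neighborhood of this arc and of $a\cup a'$ is a pair of pants whose third boundary component lies on $\partial S(V_1)$. Cap that component with a disk containing a marked point $*$. The resulting surface is $S(V_0)$ up to collars, and we obtain a homomorphism $\Mod(S(V_1))\to\Mod(S(V_0),*)$.

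Under this homomorphism $\mu(x_a)=T_{a'}T_a^{-1}$ becomes the push of $*$ along $a$. Hence each $x_u$ maps into the point-pushing subgroup $\pi_1(S(V_0),*)$, to a loop with homology class $\pm[u]$. Homologically independent elements of a free group generate a free subgroup of which they are a basis. So $\Pi$ maps injectively into $\pi_1(S(V_0),*)$.

\para{Step 4: $K(V_0)$ is central in $G(V_0)$} By Steps 2 and 3,
\[
[K(V_0),\Pi]\subset\Pi\cap\ker\mu=1.
\]
So $K(V_0)$ commutes with $x_a$. It commutes with $\sigma_f$ because $f$ has no neighbor in $V_0$. It therefore commutes with
\[
x_a\sigma_fx_a^{-1}=\sigma_{a'}\sigma_f\sigma_{a'}^{-1}=\sigma_f^{-1}\sigma_{a'}\sigma_f,
\]
hence with $\sigma_{a'}$, and hence with $\sigma_a$. The generators of $G(V_0)$ are all conjugate to $\sigma_a$ in $G(V_0)$, and $K(V_0)$ is normal. So it is central.

\para{Step 5: Conclusion} By Step 4 and Theorem \ref{thm:CS}, the group $G(V_0)$ is a central extension of $\Mod(S(V_0))[\phi]$ by $K(V_0)$. There is thus an exact sequence
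\[
H_2(\Mod(S(V_0))[\phi];\Z)\to K(V_0)\to H_1(G(V_0);\Z).
\]
The first group vanishes by Theorem \ref{thm:RW}, and $\varepsilon$ identifies the last with $\Z$. So $V_0$ is faithful.

By Step 2, an element of $K(V_1)$ has the form $xh$ with $x\in\Pi$ and $h\in G(V_0)$. Capping as in Step 3 and forgetting $*$ shows that $\mu(h)=1$. Then $\mu(x)=1$, so $x=1$. Thus $K(V_1)=K(V_0)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:B} and \ref{thm:C}}\label{sec:BC}
\subsection{Adding a vertex}
Let $V\subset I$ have a shelling of type E, and let $c\in I\setminus V$. List the neighbors of $c$ in $V$ as $u_1,\dots,u_k$ in shelling order. Assume that $k\ge1$, that $u_1$ is not the first vertex of $V$, and that $u_2,\dots,u_k$ are adjacent to $u_1$.

For $i\ge2$, relation \eqref{eq:tri} shows that one of the elements $\sigma_{u_1}^{\pm1}\sigma_{u_i}\sigma_{u_1}^{\mp1}$ commutes with $\sigma_c$. Call it $\sigma_{y_i}$. It maps to the twist about an admissible curve $y_i$. Any other vertex adjacent to exactly one of $u_1$ and $u_i$ meets $y_i$ once.

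Let $Z$ be the sequence obtained from the shelling by deleting $u_1$ and replacing $u_i$ by $y_i$ for $i\geq2$. Then $\sigma_z$ commutes with $\sigma_c$ for every $z\in Z$.

\begin{lemma}\label{lem:step}
Suppose that $V$ is faithful and that $S(V)$ has genus at least $12$. Suppose also that $Z$ begins with an E-tree, and that each member of $Z$ after the first meets some earlier member exactly once. Then $V\cup\{c\}$ is faithful.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:shell}, $\alpha=c\cap S(V)$ is a single nonseparating arc.

\para{Step 1: $Z$ is an assemblage of $S(V)\setminus\alpha$} Let $V_{(m)}$ consist of the first $m$ vertices of the shelling, and let $Z_{(m)}$ be the corresponding initial segment of $Z$. These agree until $u_1$ appears, so Lemma \ref{lem:shell} applies up to that point.

Suppose that $u_1\in V_{(m)}$. The neighbors of $c$ in $V_{(m)}$ span a connected graph, so $c$ meets $S(V_{(m)})$ in a single nonseparating arc. Cutting along it gives an injective subsurface of rank $m-1$ that contains the $m-1$ independent curves of $Z_{(m)}$. By Lemma \ref{lem:fill}, this subsurface is $S(Z_{(m)})$. In particular $S(Z)=S(V)\setminus\alpha$.

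Now suppose that $u_1\in V_{(m-1)}$, and let $z$ be the last member of $Z_{(m)}$. The cocore of the last handle of $S(V_{(m)})$ meets $z$ once and misses $Z_{(m-1)}$. So it intersects $S(Z_{(m)})$ in a single nonseparating arc. By Lemma \ref{lem:fill}, cutting along this arc gives $S(Z_{(m-1)})$. Thus $S(Z_{(m)})$ is obtained from $S(Z_{(m-1)})$ by attaching a handle over which $z$ runs once. The arc $z\cap S(Z_{(m-1)})$ is nonseparating because it meets an earlier curve once.

\para{Step 2: $\sigma_c$ commutes with $K(V)$} Let $H\le G(V)$ be generated by the $\sigma_z$ for $z\in Z$. By Theorem \ref{thm:CS},
\[
\mu(G(V))=\Mod(S(V))[\phi],\qquad\mu(H)=\Mod(S(V)\setminus\alpha)[\phi].
\]
Since $V$ is faithful, braid relations among the twists $T_z$ lift to $H$. So the generators of $H$ are conjugate in $H$, and $\varepsilon$ identifies the abelianization of $H$ with $\Z$. The same is true of $G(V)$. Both images have abelianization $\Z/24\Z$ by Theorem \ref{thm:RW}. It follows that
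\begin{equation}\label{eq:24}
\varepsilon(H\cap K(V))=24\Z=\varepsilon(K(V)).
\end{equation}
As $\varepsilon$ is injective on $K(V)$, we conclude that $K(V)\subset H$.

\para{Step 3: Conclusion} By Step 2, $K(V)$ is central in $G(V\cup\{c\})$. The quotient is generated by $G(V)/K(V)=\Mod(S(V))[\phi]$ and $\sigma_c$. In it, $\sigma_c$ commutes with $\Mod(S(V)\setminus\alpha)[\phi]$ and satisfies the braid relation with $T_{u_1}$. An earlier neighbor of $u_1$ misses $\alpha$ and meets $u_1$ once, so $S(V)\setminus(\alpha\cup u_1)$ is connected.

Proposition \ref{prop:handle} now gives a surjection
\[
\Mod(S(V\cup\{c\}))[\phi]\to G(V\cup\{c\})/K(V)
\]
whose composition with $\mu$ is the identity. Hence $K(V\cup\{c\})=K(V)$.
\end{proof}

\subsection{Adding a row}
\begin{lemma}\label{lem:row}
Let $Q$ be a rectangle of vertices with at least two rows. Let $Q^-$ be obtained by deleting its top row, and $Q^+\subset I$ by adding a new top row. Let $U\subset I\setminus Q^+$ have no neighbor in the top two rows of $Q^+$. Suppose that $U\cup Q^-$ has a shelling of type E, that $U\cup Q$ is faithful, and that $S(U\cup Q)$ has genus at least $12$. Then $U\cup Q^+$ is faithful.
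\end{lemma}
\begin{proof}
Extend the shelling by the two remaining rows, each listed from left to right. We apply Lemma \ref{lem:step} to each vertex $c=(i,j)$ of the new row in turn, taking $V$ to be the set of its predecessors.

If $c$ is leftmost, its only neighbor in $V$ is $u_1=(i,j-1)$. Otherwise its neighbors are
\[
u_1=(i-1,j-1),\qquad u_2=(i,j-1),\qquad u_3=(i-1,j).
\]
In this case $y_2$ meets $(i,j-2)$ once, and $y_3$ meets $(i-1,j-2)$ once. In both cases, every other member of $Z$ in the top two rows is adjacent to the vertex directly below it, which is an earlier member of $Z$. The hypotheses of Lemma \ref{lem:step} are therefore satisfied.
\end{proof}

The proof uses only the undirected graph, which is invariant under transposition and under the half-turn. So the lemma applies to each of the four sides of a rectangle.

\begin{lemma}\label{lem:rect}
A rectangle with at least three rows and at least nine columns has a shelling of type E.
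\end{lemma}
\begin{proof}
Translate so that the lower left corner is $(0,0)$ and the last column is $k+2$, where $k\ge6$. Begin with the E-tree
\[
(0,1),\dots,(k,1),\ (k,0),\ (k+1,2),\ (k+2,2).
\]
Continue with $(k-1,0),\dots,(0,0)$, then $(k,2),\dots,(0,2)$, and then $(k+1,1)$, $(k+2,1)$, $(k+1,0)$, $(k+2,0)$. Finish with the remaining rows, each from left to right. At every stage the earlier neighbors form a path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $I$ to be the set of all vertices, so that $G=B(\Gamma_d)/\ncl\lambda$. The set $V_1$ is faithful by Proposition \ref{prop:base}.

Shell $V_1$ in the order $Y,w,a,a'$, and let $c=(14,14)$. The neighbors of $c$ are $u_1=w$, $u_2=a$ and $u_3=a'$. Each of $y_2,y_3$ meets $v$ once and misses the rest of $Y$. So $Z=(Y,y_2,y_3)$ begins with the E-tree $Y\cup\{y_2\}$. Lemma \ref{lem:step} shows that $Y\cup[13,14]^2$ is faithful.

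The only vertex of $[13,21]^2$ adjacent to $Y$ is $w$. The union of $Y$ with any rectangle having lower left corner $w$ has a shelling of type E: list $Y$, and then the rectangle row by row. Applying Lemma \ref{lem:row} with $U=Y$, upwards and then to the right, shows that $Y\cup[13,21]^2$ is faithful. In particular the square $[13,21]^2$ is faithful.

This square contains three disjoint chains of eight curves, so it fills a surface of genus at least $12$. By Lemma \ref{lem:rect}, we may apply Lemma \ref{lem:row} with $U=\emptyset$ to enlarge it repeatedly in all four directions. Hence $I$ is faithful.

We have $S(I)=S$ by Lemma \ref{lem:fill}, and $\mu(G)=\Mod(S)[\phi]$ by Theorem \ref{thm:CS}. The kernel $K(I)$ is central. As in \eqref{eq:24}, $\varepsilon$ maps it isomorphically onto $24\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $m,n\ge11$. Take $d$ large and translate our configuration so that its arms can be prolonged in straight lines to a copy $I$ of $\mathcal T_{m,n}$. Then $G=A(\mathcal T_{m,n})/\ncl\lambda$. Starting from $V_1$, add $f$ and then the remaining vertices of the arms. Each new vertex is attached to a leaf, which we place last in the shelling, so $Z$ is itself an E-tree. By Lemma \ref{lem:step}, $I$ is faithful. As above, $\Mod(S(I))[\phi]=G/\langle\zeta\rangle$.

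For $m$ even and $n$ odd the tree has a perfect matching, so $S(I)$ has genus $(m+n+5)/2$ and one boundary component. The quadratic form of $\phi$ takes the value $1$ on each vertex. Splitting off a leaf together with its neighbor, repeatedly, gives the Arf invariant
\[
1+\left\lfloor\tfrac{m+2}4\right\rfloor+\left\lfloor\tfrac{n+1}4\right\rfloor+\eta\pmod 2,
\]
where $\eta=1$ if $(m,n)\equiv(2,1)\bmod4$ and $\eta=0$ otherwise. The two pairs in the statement give different values, so one of them realizes the framed surface $(F,\phi)$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}
Put $\overline G=\pi_1(\cP_d)/\ncl\lambda$. By Lemma \ref{lem:lambda}, $\rho_d$ factors through $\overline G$. Its image is $\Mod(\Sigma_g)[\phi_d]$ by \cite{S2,CS1}.

Let $C$ be the projective curve at the basepoint and $E\subset C$ its set of $d$ points at infinity. The interior of $S$ is $C\setminus E$. The framing is dual to the holomorphic form $dx/\partial_yP_0$, which vanishes to order $d-3$ at each point of $E$.

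Let $c\subset S$ be admissible. By Proposition \ref{prop:coc}, some conjugate of a generator in $B(\Gamma_d)$ maps to $T_c$. By Theorem \ref{thm:B}, its image in $\overline G$ depends only on $c$. Call this image $\sigma(c)$. The main point is that $\sigma(c)$ depends only on the isotopy class of $c$ in the closed surface $C$. We prove this by moving the points of $E$. Surface braids are used in a related way in \cite{BS}.

\para{Step 1: Moving the points at infinity} Let $\mathcal V$ be the space of polynomials $P(x,y)$ of degree $d$ with zero constant term and squarefree leading form. Let $\cU\subset\mathcal V\times\C$ consist of the pairs $(P,t)$ with $t$ a regular value of $P$. The curves $\{P=t\}$ are smooth and transverse to the line at infinity. So there are homomorphisms
\[
\pi_1(\cU)\to\pi_1(\cP_d),\qquad\tilde\rho:\pi_1(\cU)\to\Mod(C,E),
\]
where the points of $E$ may be permuted. The first is surjective.

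Let $\Delta\subset\pi_1(\cU)$ be the set of conjugates of the loops $\sigma_u$ by the subgroup they generate. Over the Zariski open set of those $P$ with $(d-1)^2$ distinct critical values, $\cU$ is a fiber bundle with fiber a punctured plane. Conjugation by a loop in this bundle permutes the conjugacy classes of positive loops around the punctures. The fundamental group of the bundle surjects onto $\pi_1(\cU)$. Hence $\Delta$ is invariant under conjugation by $\pi_1(\cU)$, and in $\overline G$ we have
\begin{equation}\label{eq:equiv}
\gamma\,\sigma(c)\,\gamma^{-1}=\sigma\big(\tilde\rho(\gamma)(c)\big)\qquad\text{for all }\gamma\in\pi_1(\cU).
\end{equation}

Let $N\le\Mod(C,E)$ be the image under $\tilde\rho$ of the kernel of $\pi_1(\cU)\to\pi_1(\cP_d)$. By \eqref{eq:equiv}, $\sigma(c)$ is constant on $N$-orbits. The group $N$ is normalized by the image of $\tilde\rho$, which contains the image of $\Mod(S)[\phi]$.

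\para{Step 2: $N$ contains every half-twist} Take a smooth curve that is simply tangent to the line at infinity at one point and otherwise transverse to it. A small loop around the tangency divisor near this curve is trivial in $\pi_1(\cP_d)$, and its monodromy is a half-twist. The group $\pi_1(\cU)$ surjects onto $\pi_1(\mathcal V)$, so it induces every permutation of $E$. Thus any two points of $E$ are exchanged by some half-twist in $N$.

Fix distinct points $e_1,e_2,e_3\in E$. A small loop around a point of $E$ has winding number $\pm(d-2)$. So an arc from $e_1$ to $e_2$ has a winding number modulo $d-2$, and every lift of this residue is attained by twisting at an endpoint. By Proposition \ref{prop:coc}, arcs with the same residue lie in one orbit of $\Mod(S)[\phi]$.

Choose arcs $\beta$ from $e_1$ to $e_2$ and $\beta'$ from $e_2$ to $e_3$ whose half-twists lie in $N$. Let $\delta$ be the boundary of a neighborhood of $\beta'$. Then $T_\delta\in N$ and $\langle\beta,\delta\rangle=\pm1$, while
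\[
\phi(\delta)=\pm(2d-5)\equiv\mp1\pmod{d-2}.
\]
By \eqref{eq:TL}, the arcs $T_\delta^k(\beta)$ realize every residue, and their half-twists lie in $N$. So $N$ contains the half-twist about every arc from $e_1$ to $e_2$.

\para{Step 3: Centrality} The kernel of $\Mod(C,E)\to\Mod(C)$ is the surface braid group $B_d(C)$. A braid $b$ has a total homology class $[b]\in H_1(C;\Z)$. Modulo half-twists, a push of one point is identified with the corresponding push of any other, and pushes of different points commute. So the half-twists generate the kernel of $b\mapsto[b]$. By Step 2, this kernel lies in $N$.

Suppose that admissible curves $c,c'\subset S$ are isotopic in $C$. Then $c'=b(c)$ for some braid $b$. The winding number of a curve changes by $\pm(d-3)$ each time it crosses a point of $E$, so
\[
0=\phi(c')-\phi(c)=\pm(d-3)\langle[b],c\rangle.
\]
Hence $[b]$ is represented by a loop in $C\setminus c$. Let $b_0$ push one point of $E$ along this loop. Then $bb_0^{-1}$ lies in $N$ and takes $c$ to $c'$. So $\sigma(c)=\sigma(c')$.

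Now lift an element of $K_d$ to $\gamma\in\pi_1(\cU)$. For each vertex $u$, the admissible curves $u$ and $\tilde\rho(\gamma)(u)$ are isotopic in $C$. By \eqref{eq:equiv}, $\gamma$ commutes with $\sigma_u$ in $\overline G$. Thus $Z_d=K_d/\ncl\lambda$ is central, and $[\pi_1(\cP_d),K_d]\subset\ncl\lambda$.

\para{Step 4: The reverse inclusion} The two entries of $\lambda$ map to twists about disjoint admissible curves. The curve $q_2$ meets the first once and misses the second, and the opposite holds for $p_2$. So their complement is connected. By Proposition \ref{prop:coc}, an element of $\Mod(S)[\phi]$ takes this pair to $(q,p)$. After a simultaneous conjugation, the entries of $\lambda$ therefore differ from the commuting elements $\sigma_q,\sigma_p$ by elements of $K_d$. Hence $\lambda\in[\pi_1(\cP_d),K_d]$.

\para{Step 5: The rank of $Z_d$} Write $M=\Mod(\Sigma_g)[\phi_d]$. Since $Z_d=K_d/[\pi_1(\cP_d),K_d]$, there is an exact sequence
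\[
H_2(\pi_1(\cP_d);\Z)\to H_2(M;\Z)\to Z_d\to H_1(\cP_d;\Z).
\]
The last group is finite, because $\cP_d$ is the complement of an irreducible projective hypersurface. The group $H_2(M;\Z)$ is finitely generated, because $M$ has finite index in $\Mod(\Sigma_g)$. So $Z_d$ is finitely generated.

For $g\ge9$, the space $H^2(M;\Q)$ is one-dimensional, spanned by the first Chern class of the Hodge bundle \cite{RW2}. As in \cite{Ku,S3}, this class vanishes on $\cP_d$, since $\operatorname{Pic}(\cP_d)$ is finite. The map $H^2(\pi_1(\cP_d);\Q)\to H^2(\cP_d;\Q)$ is injective, so the first map in the sequence is rationally zero. Therefore $Z_d$ has rank one. \qed

\end{document}
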